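\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\rw}{rw}
\DeclareMathOperator{\ar}{ar}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ov}{\overline}

\title{Rank-decompositions for relational structures\\ of arbitrary arity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We define rank-width for finite relational structures of any arity and give a deterministic fixed-parameter algorithm that outputs a decomposition of optimal width. The classes of bounded rank-width are exactly those that can be obtained from trees by an MSO-transduction. Hence CMSO model-checking takes polynomial time on every such class, without a decomposition being supplied. This extends the theorem of Oum and Seymour from graphs to all relational structures and solves a problem stated by Adler and Adler in 2008. The proof turns a relation into matrices by weighted parity counting, and shows that the cut-ranks of these matrices control the whole relation.
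\end{abstract}

\section{Introduction}\label{sec:intro}

Algorithms on tree-like structures usually have two stages: the input is parsed into a tree, and an automaton is run on that tree. For graphs of bounded clique-width, the second stage is the theorem of Courcelle, Makowsky and Rotics~\cite{CMR00}, which evaluates any sentence of monadic second-order logic (MSO) on a given clique-width expression. The first stage is due to Oum and Seymour~\cite{OS06}. They introduced rank-width, which is bounded on the same classes as clique-width, and found decompositions by exploiting the submodularity of the cut-rank function.

A graph class has bounded clique-width if and only if it is contained in the image of the trees under an MSO-transduction~\cite{CE12}. This condition makes sense for relations of any arity, such as uniform hypergraphs or the tables of a database. Blumensath~\cite{Blu06} characterised it by partition-width, and Boja\'nczyk~\cite{Boj23} by the ranks of matrices associated with cuts. Related measures were proposed in~\cite{GT04,FM04}. The second stage works for all these classes, but the first stage was missing. Adler and Adler~\cite{AA08} asked for a width measure that meets the following eight requirements.
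\begin{enumerate}[label=(W\arabic*),nosep]
\item It applies to all structures.
\item On graphs it is equivalent to clique-width.
\item It is bounded in terms of the tree-width of the Gaifman graph.
\item Hard problems are tractable when it is bounded.
\item It is monotone under induced substructures.
\item The map from a decomposition to its value is an MSO-transduction.
\item It is bounded on every image of the trees under an MSO-transduction.
\item For fixed $k$, a decomposition of width $k$, or of width bounded in terms of $k$, can be found in polynomial time.
\end{enumerate}
The difficulty is to obtain (W8) together with (W6) and (W7). To our knowledge this was open even for a single ternary relation.

The known algorithms for rank-width deal with graphs~\cite{OS06,HO08,KS24} and with edge-coloured graphs~\cite{KR13}, that is, with arity two. Branch-decompositions of hypergraphs can be computed~\cite{JKO21}, but for bounded arity their width is equivalent to tree-width. The usual translations to graphs do not help either. The Gaifman graph of an arbitrarily complicated structure can be complete, while the incidence graphs of cliques have unbounded clique-width. Recently, Korhonen and Oum~\cite{KO26} proved that branch-width is fixed-parameter tractable for every integer-valued symmetric submodular function. However, the natural rank of a cut is not submodular once the arity exceeds two (Example~\ref{ex:notsub}).

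\subsection{Our results}

We start from an idea of Campbell, Guillon, Kant\'e, Kim and K\"ohler~\cite{CGKKK25}. To recover a laminar tree from its leaves, they mark some leaves and test the parity of the number of marked leaves in each set of the system. A similar argument, modulo three, appears in~\cite{Boj23}. Their purpose was to define decompositions in logic, and that line of work has since led to~\cite{CK25,Sie26}. We use the parity test for another purpose, namely to lower arity.

Let $R(x,y,z)$ say that the leaf $z$ lies below the least common ancestor of the leaves $x$ and $y$, and let $P$ be the set of marked leaves. The parities examined in~\cite{CGKKK25} are the entries of the matrix
\[
M(x,y)=\bigl|\{z\in P\mid R(x,y,z)\}\bigr| \bmod 2 .
\]
This definition makes sense for every relation $R$, and the cut-rank of $M$ is submodular whatever $P$ is. A single set $P$ can miss much of $R$. We therefore replace the marks by indeterminates, which in effect considers all markings at once. Adding up the cut-ranks of the resulting matrices gives a canonical function $\rho_\A$ on the subsets of a structure $\A$. We call its branch-width the \emph{rank-width} of $\A$ and write $\rw(\A)$.

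We compare $\rho_\A(X)$ with the \emph{flattening rank} $\fr_\A(X)$, which measures the full interaction between tuples in $X$ and tuples outside $X$ (see Section~\ref{sec:prelim}).

\begin{thm}\label{thm:summary}
Fix a finite relational vocabulary with arities at most $r$, where $r\ge2$, and let $d=\lfloor r^2/4\rfloor$. Let $\A$ range over structures with $n$ elements.
\begin{enumerate}
\item The function $\rho_\A$ is symmetric and submodular, and it satisfies $\rho_\A\le d\cdot\fr_\A$ and $\fr_\A<(\rho_\A+1)^d$ (Theorem~\ref{thm:rho}).
\item Given $\A$ and $k$, a deterministic algorithm running in time $2^{O(k^2)}n^{O(1)}$ outputs a rank-decomposition of width at most $k$, or reports that $\rw(\A)>k$ (Theorem~\ref{thm:algo}).
\item A class has bounded rank-width if and only if it is contained in the image of the trees under an MSO-transduction (Theorem~\ref{thm:equiv}).
\item Given $\A$ and a sentence $\varphi$ of MSO with modulo counting, one can decide whether $\A\models\varphi$ in time $2^{O(k^2)}n^{O(1)}+f(k,\varphi)\cdot n$, where $k=\rw(\A)$ and $f$ is computable (Corollary~\ref{cor:mc}).
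\item Rank-width meets the requirements \textup{(W1)--(W8)} (Corollary~\ref{cor:AA}).
\end{enumerate}
\end{thm}

The main step is the bound $\fr_\A<(\rho_\A+1)^d$. It follows from an inequality for tensors of arbitrary order: the rank of a flattening is at most the product of the maximum ranks of the bilinear forms that cross it (Lemma~\ref{lem:two}). For order three, such an inequality was proved by Bri\"et, Christandl, Leigh, Shpilka and Zuiddam~\cite{BCLSZ23}. The second step is to eliminate the indeterminates deterministically. For this we use the rank-preserving substitution of Gabizon and Raz~\cite{GR08}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the results that we use. Section~\ref{sec:rho} defines $\rho_\A$ and compares it with the flattening rank. Section~\ref{sec:algo} contains the algorithm. Section~\ref{sec:parse} converts decompositions into parse trees and derives the last three items of Theorem~\ref{thm:summary}.

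\section{Preliminaries}\label{sec:prelim}

\subsection{Structures, cuts, decompositions}

\paragraph{Structures.}
We write $[q]=\{1,\dots,q\}$. Fix a finite vocabulary $\Sigma$ of relation names with arities in $[r]$, where $r\ge2$, and put $d=\lfloor r^2/4\rfloor$. Constants hidden in $O(\cdot)$ may depend on $\Sigma$. A \emph{structure} $\A$ has a finite non-empty universe $V$ of size $n$ and, for each $R\in\Sigma$, a subset of $V^{\ar(R)}$ that we also call $R$. Two distinct elements are adjacent in the \emph{Gaifman graph} if they occur together in a tuple of some relation.

We regard a $q$-tuple as a map $[q]\to V$. For disjoint $I,J\subseteq[q]$, $s\in V^I$ and $s'\in V^J$, we write $ss'\in V^{I\cup J}$ for the common extension of $s$ and $s'$. For $X\subseteq V$ let $\ov X=V\setminus X$. The submatrix of $M$ with rows $X$ and columns $Y$ is $M[X,Y]$.

\paragraph{Flattenings.}
Let $R$ have arity $q$, and let $X\subseteq V$ and $I\subseteq[q]$. The \emph{flattening} $R[X,I]$ is the matrix over $\F_2$ with rows indexed by $X^I$ and columns indexed by $\ov X^{\,[q]\setminus I}$, whose entry at $(s,s')$ is $1$ if and only if $ss'\in R$. The \emph{flattening rank} of $X$ is
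\[
\fr_\A(X)=\sum_{R\in\Sigma}\ \sum_{\emptyset\ne I\subsetneq[\ar(R)]}\rank R[X,I].
\]
This is a linear-algebraic form of the number of types of tuples over a cut, as used in~\cite{Blu06,Boj23}. We omit the index $\A$ when it is clear.

\paragraph{Connectivity functions.}
A function $f\colon2^V\to\mathbb N$ is a \emph{connectivity function} if $f(\emptyset)=0$, $f(X)=f(\ov X)$ and $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$. The last condition is \emph{submodularity}. Every matrix $M$ over a field satisfies
\begin{equation}\label{eq:sub}
\begin{split}
&\rank M[X_1,Y_1]+\rank M[X_2,Y_2]\\
&\qquad\ge\rank M[X_1\cap X_2,Y_1\cup Y_2]+\rank M[X_1\cup X_2,Y_1\cap Y_2],
\end{split}
\end{equation}
see~\cite{OS06}. Hence $X\mapsto\rank M[X,\ov X]$ is submodular for every $V\times V$ matrix $M$.

\begin{exa}\label{ex:notsub}
Let $Y$ and $Z$ be disjoint sets of size $m\ge3$. Take $V=Y\cup Z\cup(Y\times Z)$ and $R=\{((y,z),y,z)\mid y\in Y,\ z\in Z\}$. Then $\fr(Y)=\fr(Z)=m$ and $\fr(Y\cup Z)=m^2$, so $\fr$ is not submodular. Moreover, every connectivity function $f$ with $f\le C\cdot\fr$ has $f(Y\cup Z)\le2Cm$. For $r=3$, the exponent $d=2$ in Theorem~\ref{thm:summary}(1) is therefore optimal among all connectivity functions.
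\end{exa}

\paragraph{Branch-decompositions.}
A \emph{branch-decomposition} of $V$ is a tree of maximum degree at most three whose set of leaves is $V$. Removing an edge divides the leaves into two sets, which we say are \emph{displayed}. The \emph{$f$-width} of the tree is the maximum of $f$ over the displayed sets, or $0$ if $n=1$. The \emph{branch-width} of $f$ is the least $f$-width of a branch-decomposition.

\begin{thm}[Korhonen and Oum~\cite{KO26}]\label{thm:KO}
Let $f$ be a connectivity function on an $n$-element set that can be evaluated in time $\gamma$. Given $k$, one can deterministically find a branch-decomposition of $f$-width at most $k$, or report that there is none, in time $2^{O(k^2)}\gamma\,n^{O(1)}$.
\end{thm}

If one only wants polynomial time for each fixed $k$, as in (W8), the earlier algorithm of Oum and Seymour~\cite{OS07} can be used instead.

\subsection{Logic and transductions}

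CMSO is the extension of MSO by predicates that test the size of a set modulo fixed integers. We refer to~\cite{CE12} for both logics and for the facts recalled here. Trees given as inputs to transductions are finite, rooted and labelled over a finite alphabet.

An \emph{MSO-transduction} colours its input non-deterministically with a fixed number of colours and makes a fixed number of copies of each element. It then defines the universe and the relations of the output by MSO-formulas, and it may discard inputs that fail a given sentence. It is \emph{deterministic} if it uses no colouring. CMSO-transductions are defined likewise. Transductions are closed under composition. By the Backwards Translation Theorem, a CMSO-sentence about the output of a deterministic transduction can be effectively rewritten as a CMSO-sentence about its input. On labelled binary trees, a CMSO-sentence can be effectively converted into a finite tree automaton.

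\section{Obtaining a connectivity function from a relational structure}\label{sec:rho}

Fix a structure $\A$. A \emph{weighting} is a tuple $w=(w_1,\dots,w_r)$ of maps from $V$ to a field of characteristic two. For $R\in\Sigma$ of arity $q$ and distinct $i,j\in[q]$, define the $V\times V$ matrix
\[
M^w_{R,i,j}(x,y)=\sum_{\substack{t\in R\\ t_i=x,\ t_j=y}}\ \prod_{\ell\in[q]\setminus\{i,j\}}w_\ell(t_\ell).
\]
Put
\[
\rho^w_{R,i,j}(X)=\rank M^w_{R,i,j}[X,\ov X]
\qquad\text{and}\qquad
\rho^w(X)=\sum_{R\in\Sigma}\ \sum_{i\ne j}\rho^w_{R,i,j}(X),
\]
where the inner sum is over ordered pairs.

Two kinds of weightings are of particular interest. If each $w_\ell$ takes values in $\F_2$, then it marks a subset of $V$, and the matrix counts marked extensions of $(x,y)$ modulo two. We then call $M^w_{R,i,j}$ a \emph{parity matrix} of $\A$. In the \emph{generic} weighting, the values $w_\ell(v)=p_{\ell,v}$ are independent indeterminates over $\F_2$. For this weighting we drop the superscript and write $M_{R,i,j}$, $\rho_{R,i,j}$ and $\rho=\rho_\A$. Every minor of $M^w_{R,i,j}$ is an evaluation of the corresponding minor of $M_{R,i,j}$, so
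\begin{equation}\label{eq:special}
\rho^w_{R,i,j}(X)\le\rho_{R,i,j}(X)\qquad\text{for every weighting $w$.}
\end{equation}

\begin{thm}\label{thm:rho}
For every weighting $w$, the function $\rho^w$ is a connectivity function. For the generic weighting and every $X\subseteq V$,
\[
\rho(X)\le d\cdot\fr(X)\qquad\text{and}\qquad\fr(X)<(\rho(X)+1)^d.
\]
\end{thm}

A \emph{rank-decomposition} of $\A$ is a branch-decomposition of $V$, and its \emph{width} is its $\rho$-width. The \emph{rank-width} $\rw(\A)$ is the branch-width of $\rho$. We prove Theorem~\ref{thm:rho} in Section~\ref{ssec:proof}, after two lemmas of multilinear algebra.

\subsection{Spans of multilinear maps}

In this subsection $F$ is an infinite field, and all vector spaces are finite-dimensional over $F$. For a multilinear map $\phi\colon E_1\times\dots\times E_s\to W$, a \emph{$j$-th partial map} is a linear map $E_j\to W$ obtained by fixing all other arguments. The following lemma says that if the partial maps have small rank, then the whole image lies in a small subspace.

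\begin{lem}\label{lem:one}
Let $\phi\colon E_1\times\dots\times E_s\to W$ be multilinear. Suppose that, for each $j\in[s]$, every $j$-th partial map has rank at most $k_j$. Then the span of the image of $\phi$ has dimension at most $k_1\cdots k_s$.
\end{lem}
\begin{proof}
We may assume that $\phi\ne0$ and that $k_j$ is the maximum rank of a $j$-th partial map. Fix bases. For each $j$, some $k_j\times k_j$ minor of the $j$-th partial map is a non-zero polynomial in the other arguments. Some coordinate of $\phi$ is a non-zero polynomial as well. As $F$ is infinite, there is a point $a=(a_1,\dots,a_s)$ at which none of these $s+1$ polynomials vanishes.

The $j$-th partial map at $a$ has rank $k_j$ and sends $a_j$ to $\phi(a)\ne0$. So it is injective on some subspace $L_j\subseteq E_j$ of dimension $k_j$ that contains $a_j$. For $0\le j\le s$, let $W_j$ be the span of
\[
\phi(L_1\times\dots\times L_j\times E_{j+1}\times\dots\times E_s).
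\]
Then $W_0$ is the span of the image, and $\dim W_s\le k_1\cdots k_s$ by multilinearity. It remains to show that $W_{j-1}\subseteq W_j$ for every $j\in[s]$.

Let $B=\prod_{\ell<j}L_\ell\times\prod_{\ell>j}E_\ell$. For $b\in B$, let $\phi_b\colon E_j\to W$ be the corresponding partial map. The tuple $(a_\ell)_{\ell\ne j}$ lies in $B$, and its partial map is injective on $L_j$. Hence some $k_j\times k_j$ minor $\mu(b)$ of the restriction of $\phi_b$ to $L_j$ is a non-zero polynomial on $B$. Whenever $\mu(b)\ne0$, we have $\dim\phi_b(L_j)=k_j\ge\dim\phi_b(E_j)$, and so
\[
\phi_b(E_j)=\phi_b(L_j)\subseteq W_j .
\]
Let $x\in E_j$, and let $\omega$ be a linear form on $W$ that vanishes on $W_j$. We have shown that $\mu(b)\cdot\omega(\phi_b(x))=0$ for all $b\in B$. Polynomial functions on a vector space over an infinite field form an integral domain. Thus $\omega(\phi_b(x))=0$ for all $b\in B$. Since $\omega$ was arbitrary, $\phi_b(x)\in W_j$. The vectors $\phi_b(x)$ span $W_{j-1}$, which completes the proof.
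\end{proof}

We now apply this lemma on each side of a cut.

\begin{lem}\label{lem:two}
Let $\Phi\colon E_1\times\dots\times E_q\to F$ be multilinear, and let $I,J$ be a partition of $[q]$ into non-empty sets. Suppose that, for all $i\in I$ and $j\in J$, every bilinear form on $E_i\times E_j$ obtained by fixing the other arguments of $\Phi$ has rank at most $k_{ij}$. Then $\Phi$, viewed as a bilinear form on $\bigl(\bigotimes_{i\in I}E_i\bigr)\times\bigl(\bigotimes_{j\in J}E_j\bigr)$, has rank at most $\prod_{i\in I}\prod_{j\in J}k_{ij}$.
\end{lem}
\begin{proof}
Let $W$ be the space of multilinear forms on $\prod_{j\in J}E_j$. Define the multilinear map $\phi\colon\prod_{i\in I}E_i\to W$ by $\phi(a)=\Phi(a,\cdot)$. The rank in question is the dimension of the span of the image of $\phi$. By Lemma~\ref{lem:one}, it suffices to show that for $i\in I$ every $i$-th partial map $\theta\colon E_i\to W$ of $\phi$ has rank at most $\prod_{j\in J}k_{ij}$.

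Define the multilinear map $\psi\colon\prod_{j\in J}E_j\to E_i^*$ by $\psi(b)(x)=\theta(x)(b)$. The common kernel of the forms $\psi(b)$ is $\ker\theta$, so these forms span a space of dimension $\rank\theta$. A $j$-th partial map $E_j\to E_i^*$ of $\psi$ is one of the bilinear forms in the hypothesis, and so it has rank at most $k_{ij}$. Applying Lemma~\ref{lem:one} to $\psi$ gives $\rank\theta\le\prod_{j\in J}k_{ij}$.
\end{proof}

\subsection{The connectivity function}\label{ssec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
Each $\rho^w_{R,i,j}$ vanishes on $\emptyset$ and is submodular by~\eqref{eq:sub}. The matrix $M^w_{R,j,i}$ is the transpose of $M^w_{R,i,j}$, so $\rho^w_{R,j,i}(\ov X)=\rho^w_{R,i,j}(X)$. Hence the sum $\rho^w$ is a connectivity function.

For the first inequality, fix $R$ of arity $q$ and distinct $i,j\in[q]$. Group the tuples $t$ in the definition of $M_{R,i,j}[X,\ov X]$ according to the set $I=\{\ell\mid t_\ell\in X\}$. This gives
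\[
M_{R,i,j}[X,\ov X]=\sum_{I\subseteq[q],\ i\in I,\ j\notin I}P_I\cdot R[X,I]\cdot Q_I .
\]
Here $P_I(x,s)=\prod_{\ell\in I\setminus\{i\}}p_{\ell,s_\ell}$ if $s_i=x$, and $P_I(x,s)=0$ otherwise. Similarly, $Q_I(s',y)=\prod_{\ell\in[q]\setminus(I\cup\{j\})}p_{\ell,s'_\ell}$ if $s'_j=y$, and $Q_I(s',y)=0$ otherwise. Rank does not change under field extension, so
\[
\rho_{R,i,j}(X)\le\sum_{I\subseteq[q],\ i\in I,\ j\notin I}\rank R[X,I].
\]
When we sum over $(i,j)$, each set $I$ is counted $|I|(q-|I|)\le d$ times. Thus $\rho(X)\le d\cdot\fr(X)$.

For the second inequality, fix $R$ of arity $q$ and a set $\emptyset\ne I\subsetneq[q]$. Let $F$ be the algebraic closure of $\F_2$. Let $E_\ell$ be the space of maps $V\to F$ that vanish outside $X$ if $\ell\in I$, and the space of those that vanish on $X$ if $\ell\notin I$. Define
\[
\Phi(w_1,\dots,w_q)=\sum_{t\in R}\ \prod_{\ell\in[q]}w_\ell(t_\ell).
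\]
In the standard bases, the bilinear form in the conclusion of Lemma~\ref{lem:two} has matrix $R[X,I]$. If $i\in I$ and $j\notin I$, then fixing the arguments other than $i$ and $j$ gives the bilinear form with matrix $M^w_{R,i,j}[X,\ov X]$, for a weighting $w$ over $F$. By~\eqref{eq:special}, its rank is at most $\rho_{R,i,j}(X)$. Lemma~\ref{lem:two} yields
\[
\rank R[X,I]\le\prod_{i\in I}\ \prod_{j\in[q]\setminus I}\rho_{R,i,j}(X).
\]
For different pairs $(R,I)$, the right-hand sides are formally different monomials in the numbers $\rho_{R,i,j}(X)$, of degrees between $1$ and $d$. All of them occur in the expansion of $(1+\sum_{R,i,j}\rho_{R,i,j}(X))^d$, and so does the constant $1$. Hence $\fr(X)+1\le(\rho(X)+1)^d$.
\end{proof}

\subsection{Parity matrices}

On any single cut, the generic weighting can be replaced by sets of marks at the cost of a constant factor. This will give a characterisation of bounded rank-width without indeterminates. We use the following lemma of Dvir, Kopparty, Saraf and Sudan~\cite{DKSS13}. If $D$ is a non-zero polynomial of degree at most $m$ in $n$ variables over a field, and $S$ is a finite non-empty subset of the field, then the average order of vanishing of $D$ on $S^n$ is at most $m/|S|$.

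\begin{lem}\label{lem:parity}
For all $R$, $i$, $j$ and $X$, there is a weighting $w$ over $\F_2$ with $\rho^w_{R,i,j}(X)\ge2^{2-r}\rho_{R,i,j}(X)$.
\end{lem}
\begin{proof}
Let $K$ be a field containing $\F_2$. Let $N(p)$ be an $m\times m$ matrix of linear forms over $K$ in variables $p=(p_v)_{v\in V}$, with $\det N(p)\ne0$. Suppose that $N(a)$ has rank $m-c$ at a point $a$. Expand $\det(N(a)+N(p))$ by multilinearity in the rows. Every term that takes more than $m-c$ rows from $N(a)$ is zero. So $\det N$ vanishes at $a$ to order at least $c$. By the lemma just quoted, $N(a)$ has rank at least $m/2$ for some $a\in\F_2^V$.

For each position $\ell\notin\{i,j\}$ of $R$, the entries of $M_{R,i,j}[X,\ov X]$ are linear forms in $(p_{\ell,v})_{v\in V}$ over the field generated by the other indeterminates. Apply the first paragraph to a non-singular square submatrix of maximum size. This replaces the variables $p_{\ell,v}$ by elements of $\F_2$ and keeps at least half of the rank. The entries remain linear in each other group of variables, so we can repeat this for all of the at most $r-2$ positions.
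\end{proof}

\section{Computing rank-decompositions from relational structures}\label{sec:algo}

\begin{thm}\label{thm:algo}
There is a deterministic algorithm that, given a structure $\A$ with $n$ elements and an integer $k\ge0$, runs in time $2^{O(k^2)}n^{O(1)}$ and either outputs a rank-decomposition of $\A$ of width at most $k$ or correctly reports that $\rw(\A)>k$.
\end{thm}

We cannot apply Theorem~\ref{thm:KO} to $\rho$ directly. Evaluating $\rho$ means computing the rank of a symbolic matrix, for which no deterministic polynomial-time algorithm is known. Nor can we simply truncate $\rho$ at $k+1$, since truncation may destroy submodularity. Instead we construct one explicit weighting that gives the correct value on all cuts of small rank.

\subsection{Faithful weightings}

Call a weighting $w$ \emph{$m$-faithful} if, for all $R$, $i$ and $j$, every non-zero minor of $M_{R,i,j}$ of order at most $m$ remains non-zero in $M^w_{R,i,j}$. We first deal with one group of variables. The determinant argument in the next proof is that of Gabizon and Raz~\cite{GR08}.

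\begin{lem}\label{lem:subst}
Given $m,n\ge1$, one can compute in time $2^{O(m^2)}n^{O(1)}$ polynomials $\pi_1,\dots,\pi_n\in\F_2[\xi]$ of degree at most $2^{O(m^2)}n$ with the following property. Let $K$ be any field containing $\F_2$, and let $D\ne0$ be the determinant of a square matrix of order at most $m$ whose entries are linear forms in $p_1,\dots,p_n$ over $K$. Then $D(\pi_1,\dots,\pi_n)\ne0$ in $K[\xi]$.
\end{lem}
\begin{proof}
Let $L=m^2$. Choose positive integers $e_1,\dots,e_L$ such that different multisets of at most $m$ indices give different sums. This can be done greedily. The next integer $e$ only has to avoid the equations $ce=\sigma-\sigma'$, where $c\in[m]$ and $\sigma,\sigma'$ are sums of at most $m$ earlier terms. There are at most $L^m$ such sums, so we can take $e\le mL^{2m}+1$. Put $N=m^3n+1$ and
\[
\pi_v(\xi)=\sum_{j=1}^{L}\xi^{\,vj+Ne_j}\qquad(v\in[n]).
\]
The bounds on the degree and on the running time follow.

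Let $D$ be as in the statement. Choose a basis $\lambda_1,\dots,\lambda_h$ of the $K$-span of the entries of the matrix. Then $h\le L$, and $D=H(\lambda_1,\dots,\lambda_h)$ for a non-zero polynomial $H$ over $K$. Let $g_i(z)=\lambda_i(z,z^2,\dots,z^n)$. By taking the basis in echelon form, we may assume that $\deg g_1<\dots<\deg g_h$.

Take new indeterminates $\alpha,s_1,\dots,s_L$ and substitute $p_v=\sum_{j=1}^L\alpha^{vj}s_j$. Then $\lambda_i$ becomes $\sum_{j=1}^Lg_i(\alpha^j)s_j$. In the determinant of $\bigl(g_i(\alpha^j)\bigr)_{i,j\in[h]}$, the term of a permutation $\tau$ has degree $\sum_i\tau(i)\deg g_i$ in $\alpha$. By the rearrangement inequality, the identity is the only permutation that maximises this degree. So the determinant is non-zero. The $h$ new linear forms are therefore linearly independent over $K(\alpha)$, and hence algebraically independent over $K(\alpha)$. It follows that $D$ becomes a non-zero polynomial $D'\in K[\alpha,s_1,\dots,s_L]$.

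The polynomial $D'$ has degree at most $mnL<N$ in $\alpha$, and total degree at most $m$ in the $s_j$. By the choice of the $e_j$, the substitution $\alpha=\xi$, $s_j=\xi^{Ne_j}$ sends its monomials to different powers of $\xi$. The result is thus non-zero, and it equals $D(\pi_1,\dots,\pi_n)$.
\end{proof}

\begin{lem}\label{lem:faithful}
Given $\A$ and $m\ge1$, one can compute in time $2^{O(m^2)}n^{O(1)}$ an $m$-faithful weighting whose values are polynomials in $\F_2[\xi]$ of degree at most $2^{O(m^2)}n^r$.
\end{lem}
\begin{proof}
Identify $V$ with $[n]$. Take the polynomials $\pi_v$ of Lemma~\ref{lem:subst}, and let $\Delta$ be their maximum degree. Define
\[
w_\ell(v)=\pi_v\bigl(\xi^{(m\Delta+1)^{\ell-1}}\bigr).
\]
These polynomials have degree at most $(m\Delta+1)^r$, which gives the stated bounds.

Let $D$ be a non-zero minor of $M_{R,i,j}$ of order at most $m$. Go through the positions $\ell\notin\{i,j\}$ of $R$ one at a time, and substitute $\pi_v(\xi_\ell)$ for each $p_{\ell,v}$, where $\xi_\ell$ is a new indeterminate. At each step the entries are linear forms in $(p_{\ell,v})_{v\in V}$ over the field $K$ generated by all other indeterminates present. By Lemma~\ref{lem:subst}, the determinant stays non-zero.

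We end with a non-zero polynomial in $\F_2[\xi_1,\dots,\xi_r]$ of degree at most $m\Delta$ in each variable. The substitution $\xi_\ell=\xi^{(m\Delta+1)^{\ell-1}}$ sends its monomials to different powers of $\xi$. Hence the corresponding minor of $M^w_{R,i,j}$ is non-zero.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
The algorithm has three steps.
\begin{enumerate}[nosep]
\item Compute a $(k+1)$-faithful weighting $w$ by Lemma~\ref{lem:faithful}.
\item Compute the matrices $M^w_{R,i,j}$.
\item Run the algorithm of Theorem~\ref{thm:KO} on $\rho^w$ and $k$, and return its answer.
\end{enumerate}
The third step is allowed because $\rho^w$ is a connectivity function by Theorem~\ref{thm:rho}.

We claim that $\rho^w(X)\le k$ if and only if $\rho(X)\le k$. By~\eqref{eq:special} we have $\rho^w(X)\le\rho(X)$. Conversely, suppose that $\rho^w(X)\le k$. Faithfulness gives
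\[
\min\{\rho_{R,i,j}(X),\,k+1\}\le\rho^w_{R,i,j}(X)\le k
\]
for all $R,i,j$. So the minimum equals $\rho_{R,i,j}(X)$, and summing gives $\rho(X)\le\rho^w(X)\le k$. By the claim, a branch-decomposition has $\rho^w$-width at most $k$ if and only if it has $\rho$-width at most $k$. The answer is therefore correct.

The matrix entries are polynomials over $\F_2$ in one variable, of degree $2^{O(k^2)}n^{O(1)}$. Fraction-free Gaussian elimination computes the rank of such a matrix in time polynomial in $n$ and in this degree. So $\rho^w$ can be evaluated in time $2^{O(k^2)}n^{O(1)}$, and the running time follows from Theorem~\ref{thm:KO}.
\end{proof}

\begin{rem}
The algorithm also approximates the width defined by the flattening rank. If $\A$ has a branch-decomposition of $\fr$-width at most $b$, then $\rw(\A)\le db$ by Theorem~\ref{thm:rho}. Running the algorithm with $k=db$ gives a branch-decomposition of $\fr$-width less than $(db+1)^d$.
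\end{rem}

\section{Parsing structures of bounded rank-width}\label{sec:parse}

We now connect rank-width with logic. The arguments in this section are the standard ones for tree-like structures (compare~\cite{Blu06,Boj23,CE12}). We include them so that the result does not depend on a particular definition of clique-width for structures.

\subsection{Obtaining parse trees from rank-decompositions}

Let $c\ge2$. A \emph{$c$-parse tree} is a rooted tree in which every inner node has a left and a right child, with the following labels.
\begin{itemize}[nosep]
\item A leaf $v$ carries a value $\lambda_v(R,I)\in[c]$ for each $R\in\Sigma$ and each $I\subseteq[\ar(R)]$.
\item An inner node $u$ carries a map $\lambda_u(R,I_1,I_2)\colon[c]^2\to[c]$ for each $R\in\Sigma$ and each pair of disjoint sets $I_1,I_2\subseteq[\ar(R)]$.
\end{itemize}
For fixed $c$, there are finitely many possible labels.

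The \emph{value} of a parse tree is the following structure on its set $V$ of leaves. Let $X_u$ be the set of leaves below a node $u$. For $R\in\Sigma$ and $t\in V^{\ar(R)}$, put $I_u=\{\ell\mid t_\ell\in X_u\}$. Define a \emph{state} $a_u\in[c]$ at each node by
\[
a_v=\lambda_v(R,I_v),\qquad a_u=\lambda_u(R,I_{u_1},I_{u_2})(a_{u_1},a_{u_2}),
\]
where $v$ is a leaf and $u$ is an inner node with children $u_1,u_2$. The tuple $t$ belongs to $R$ if and only if the root has state $1$.

Given $t$, the conditions $\ell\in I_u$ are MSO-definable. An MSO-formula can therefore quantify over the assignment of states and check it at every node. So, for fixed $c$, the value map is a deterministic MSO-transduction.

\begin{lem}\label{lem:parse}
Let $c=2^{(k+1)^d}$. Given $\A$ and a rank-decomposition of width at most $k$, one can compute a $c$-parse tree with value $\A$ in time $n^{O(1)}+c^{O(1)}n$.
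\end{lem}
\begin{proof}
Suppress the nodes of degree two. If $n>1$, subdivide one edge and take the new node as the root. Order the children arbitrarily. Every set $X_u$ is displayed or equal to $V$, so $\fr(X_u)<(k+1)^d$ by Theorem~\ref{thm:rho}.

Fix $R$ of arity $q$. Each matrix $R[X_u,I]$ has at most $c$ different rows. For $\emptyset\ne I\subsetneq[q]$ this follows from the bound on its rank. For $I=\emptyset$ there is only one row, and for $I=[q]$ there is only one column. Give the different rows of each matrix different numbers from $[c]$. For $I=[q]$, use number $1$ for the row $(1)$ and number $2$ for the row $(0)$. For $s\in X_u^I$, let $\nu_u(s)$ be the number of its row.

For a leaf $v$, let $\lambda_v(R,I)=\nu_v(s)$, where $s$ is the only element of $\{v\}^I$. Now let $u$ have children $u_1,u_2$, let $I_1,I_2$ be disjoint, and take $s_1\in X_{u_1}^{I_1}$ and $s_2\in X_{u_2}^{I_2}$. If $s'$ indexes a column of $R[X_u,I_1\cup I_2]$, then $s_2s'$ indexes a column of $R[X_{u_1},I_1]$. Hence replacing $s_1$ by a tuple with the same number does not change whether $s_1s_2s'\in R$. The same holds for $s_2$. So $\nu_u(s_1s_2)$ is a function of $\nu_{u_1}(s_1)$ and $\nu_{u_2}(s_2)$. Let $\lambda_u(R,I_1,I_2)$ be this function, extended arbitrarily to $[c]^2$.

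By induction, the state at $u$ for a tuple $t$ is $\nu_u(t|_{I_u})$. At the root this is $1$ if and only if $t\in R$. All the numbers $\nu_u(s)$ can be computed in time $n^{O(r)}$, and writing the labels takes time $c^{O(1)}n$.
\end{proof}

\begin{lem}\label{lem:converse}
For every CMSO-transduction from trees to $\Sigma$-structures, the outputs have bounded rank-width.
\end{lem}
\begin{proof}
All trees are MSO-transductions of binary trees, so we may assume that the input $T$ is binary. We absorb the colouring into its labels. For a constant $m$, the universe $V$ of the output is a subset of $V(T)\times[m]$. We say that $(u,a)$ \emph{lies over} the node $u$. For each relation and each choice of copy indices, membership of a tuple is defined by a fixed CMSO-formula in the nodes over which its elements lie. Let $h$ bound the quantifier ranks and moduli of these formulas. By a \emph{type} we mean a CMSO-theory with quantifier rank and moduli at most $h$.

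Call $X\subseteq V$ \emph{anchored} at $u$ if it consists of all elements over proper descendants of $u$, together with some of the elements over $u$. Let $T_u$ be the subtree rooted at $u$, and let $T^u$ be $T$ without the proper descendants of $u$. Then $T$ is obtained by gluing $T_u$ and $T^u$ at $u$. The elements of $X$ lie over nodes of $T_u$, and those of $\ov X$ lie over nodes of $T^u$.

By the Feferman--Vaught composition theorem~\cite{Mak04}, the type of $(T,\bar x,\bar y)$ is determined by the types of $(T_u,u,\bar x)$ and $(T^u,u,\bar y)$. So the row of $s\in X^I$ in $R[X,I]$ is determined by the copy indices of $s$ and the type of its nodes in $(T_u,u)$. There are boundedly many such data. Hence $\fr$ is bounded on anchored sets. It is also bounded on singletons, whose flattenings have one row.

Build a rooted binary tree with leaf set $V$ by going through $T$ from the leaves upwards. At a node $u$, join the non-empty trees built for its children, and then attach the elements over $u$ one at a time. The leaf set of each subtree is anchored or is a singleton. By Theorem~\ref{thm:rho}, the function $\rho$ is bounded on these sets and on their complements. We have thus obtained a rank-decomposition of bounded width.
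\end{proof}

\begin{thm}\label{thm:equiv}
For a class $\mathcal C$ of $\Sigma$-structures, the following are equivalent.
\begin{enumerate}[nosep]
\item $\mathcal C$ has bounded rank-width.
\item For some $c$, every structure in $\mathcal C$ is the value of a $c$-parse tree.
\item $\mathcal C$ is contained in the image of the trees under an MSO-transduction.
\item $\mathcal C$ is contained in the image of the trees under a CMSO-transduction.
\item For some $k$, every $\A\in\mathcal C$ has a branch-decomposition such that $\rank M[X,\ov X]\le k$ for every displayed set $X$ and every parity matrix $M$ of $\A$.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma~\ref{lem:parse} gives (1)$\Rightarrow$(2). The value map is an MSO-transduction, so (2)$\Rightarrow$(3)$\Rightarrow$(4). Lemma~\ref{lem:converse} gives (4)$\Rightarrow$(1). Finally, (1)$\Rightarrow$(5) follows from~\eqref{eq:special}, and (5)$\Rightarrow$(1) follows from Lemma~\ref{lem:parity}.
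\end{proof}

\subsection{Application to model-checking}

\begin{cor}\label{cor:mc}
Given a structure $\A$ and a CMSO-sentence $\varphi$, one can decide whether $\A\models\varphi$ in time $2^{O(k^2)}n^{O(1)}+f(k,\varphi)\cdot n$, where $k=\rw(\A)$ and $f$ is computable.
\end{cor}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:algo} with the parameters $0,1,2,\dots$ until it returns a decomposition. This happens at $k=\rw(\A)$. Convert the decomposition into a $c$-parse tree by Lemma~\ref{lem:parse}. Translate $\varphi$ backwards through the value map, and convert the resulting sentence into a tree automaton. The automaton depends only on $k$ and $\varphi$. Run it on the parse tree.
\end{proof}

By Theorem~\ref{thm:equiv}, this gives a polynomial-time algorithm for each CMSO-property on every image of the trees under a transduction. The degree of the polynomial depends only on $\Sigma$, and the algorithm needs to know neither the transduction nor a tree that produces the input.

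\subsection{Application to the problem of Adler and Adler}

\begin{cor}\label{cor:AA}
Rank-width meets \textup{(W1)--(W8)}, where rank-decompositions are presented as the parse trees of Lemma~\ref{lem:parse}.
\end{cor}
\begin{proof}
Requirement (W1) holds by definition. Requirement (W4) is Corollary~\ref{cor:mc}, (W6) was observed before Lemma~\ref{lem:parse}, and (W7) is Lemma~\ref{lem:converse}. Theorem~\ref{thm:algo} and Lemma~\ref{lem:parse} give (W8).

For (W2), let $\A$ be an undirected graph with edge relation $E$. Both $M_{E,1,2}$ and $M_{E,2,1}$ are its adjacency matrix. So $\rw(\A)$ is twice the usual rank-width, which is equivalent to clique-width~\cite{OS06}.

For (W3), suppose that the Gaifman graph has tree-width $b$. Take a tree-decomposition of width $b$ whose tree has maximum degree at most three, and in which each $v\in V$ has its own leaf with bag $\{v\}$. The minimal subtree containing these leaves is a branch-decomposition. Let $X$ be displayed by one of its edges, and let $S$ be the intersection of the bags at the two ends of that edge. Every edge of the Gaifman graph between $X$ and $\ov X$ has an end in $S$. So every non-zero entry of $M_{R,i,j}[X,\ov X]$ lies in one of the $|S|\le b+1$ rows and columns indexed by $S$. Thus $\rw(\A)\le|\Sigma|\,r(r-1)(b+1)$.

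For (W5), let $\A'$ be the substructure induced by $V'\subseteq V$. Let $w$ be generic on $V'$ and zero elsewhere. The generic matrices of $\A'$ are the matrices $M^w_{R,i,j}[V',V']$. By~\eqref{eq:special}, we have $\rho_{\A'}(X\cap V')\le\rho_\A(X)$ for every $X\subseteq V$. Restricting a rank-decomposition of $\A$ to the minimal subtree containing $V'$ therefore gives $\rw(\A')\le\rw(\A)$.
\end{proof}

\section{Conclusion}

Weighted parity counting associates with every finite relational structure a connectivity function that is polynomially equivalent to its flattening rank. As a result, every class of structures that can be described by trees can also be parsed efficiently, whatever the arity.

Two questions remain open. First, the exponent $\lfloor r^2/4\rfloor$ in Theorem~\ref{thm:rho} is optimal for $r\le3$, but we do not know the best exponent for larger $r$. Second, Theorem~\ref{thm:equiv}(5) asks for one decomposition that serves all parity matrices of a structure. Is it enough that, for every $t$, any $t$ parity matrices have a common decomposition of width bounded in terms of $t$? A fixed number of parity matrices can be produced by a CMSO-transduction. A positive answer would therefore extend to all arities the theorem of Courcelle and Oum~\cite{CO07} that graph classes with a decidable CMSO-theory have bounded clique-width.

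\end{document}
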